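# The Tverberg–Vrećica conjecture holds in codimension two and fails in every higher codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1993 Tverberg and Vrećica conjectured a common generalization of Tverberg's theorem, the ham sandwich theorem and the center transversal theorem. We prove the conjecture for transversals of codimension 2 and disprove it in every codimension $m\ge 3$. More precisely, for $m\ge3$ and a prescribed set of allowed numbers of parts, the conjecture holds in all dimensions if and only if these numbers are powers of a single prime $p$ with $pm$ even. Thus the hypotheses of Karasev's 2007 theorem are necessary, even for convex hulls of finite sets in general position.

## 1. Introduction

Put $n(m,r)=(r-1)(m+1)+1$. Tverberg's theorem [15] says that any $n(m,r)$ points of $\mathbb R^m$ can be partitioned into $r$ parts whose convex hulls have a common point. The following transversal version is one of the long-standing problems of the subject; see the survey [3].

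**Conjecture (Tverberg–Vrećica [16]).** *Let $S_0,\dots,S_k\subset\mathbb R^{k+m}$ be sets with $|S_i|=n(m,r_i)$. Then each $S_i$ can be partitioned into $r_i$ parts so that a single $k$-dimensional affine flat meets the convex hulls of all the parts.*

We call $m$ the *codimension*.

### Previous results

The case $k=0$ is Tverberg's theorem. Tverberg and Vrećica [16] proved the case $m=1$. For $m=2$ they proved a weaker statement, with two extra points in each set. Živaljević [19] proved the conjecture when $k$ and $k+m$ are odd and all $r_i$ equal the same odd prime. Vrećica [17] proved it when all $r_i=2$. The strongest result contains these last two.

**Theorem (Karasev [10]).** *The conjecture holds if all $r_i$ are powers of one prime $p$ and $pm$ is even.*

Blagojević, Matschke and Ziegler [6] gave another proof and a colorful version. Sadovek and Soberón [13] proved complex analogues, and list the remaining cases as open.

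Karasev's theorem holds for continuous images of simplices. In that generality some arithmetic hypothesis is needed, because the topological Tverberg conjecture fails when the number of parts is not a prime power [12, 11, 5]. Those counterexamples say nothing about convex hulls. Tverberg's theorem holds for every $r$, and so does its recent extension to polytopes [1].

### New results

**Theorem A.** *The Tverberg–Vrećica conjecture holds for $m=2$, for all $k\ge0$ and all $r_0,\dots,r_k\ge1$.*

**Theorem B.** *Let $m\ge3$ and $r_0,r_1\ge2$. Suppose there is no prime $p$ such that $pm$ is even and both $r_0$ and $r_1$ are powers of $p$. Then there is $k_0$ such that the conjecture fails in $\mathbb R^{k+m}$ for every $k\ge k_0$ and all $r_2,\dots,r_k\ge2$. The points of the counterexample can be taken rational and in general position.*

For example, taking $r_0=3$ and all other $r_i=2$ gives counterexamples in every codimension $m\ge3$. Taking $m=3$ and all $r_i=3$ gives counterexamples consisting of $d-2$ sets of nine points in $\mathbb R^d$, for all large $d$. The stronger colorful conjecture of [6] therefore fails too, even when all $r_i$ equal the same prime.

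Together with the earlier results, these theorems give a classification.

**Theorem C.** *Let $m\ge1$ and let $\mathcal R$ be a nonempty set of integers greater than 1. The conjecture holds in codimension $m$ for all $k$ and all $r_0,\dots,r_k\in\mathcal R$ if and only if*

1. *$m\le2$, or*
2. *all elements of $\mathcal R$ are powers of one prime $p$, and $pm$ is even.*

*Proof from Theorems A and B.* Sufficiency follows from [16], Theorem A and Karasev's theorem. If neither condition holds, then some $r_0,r_1\in\mathcal R$, possibly equal, satisfy the hypothesis of Theorem B. ∎

Our proof gives no explicit value of $k_0$. It does not decide the remaining cases with small $k$, such as line transversals in $\mathbb R^4$.

### Method

Bárány and Karasev [2, Lemma 5.1] showed that a nonzero Euler class forces a colorful Carathéodory theorem in some fiber of a vector bundle. We study the corresponding question for Tverberg's theorem. It is governed by the space $U_r$ of configurations for which the origin is not a Tverberg point, and by the sphere of constant configurations $(v,\dots,v)$ in that space.

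In the plane we construct an equivariant map $U_r\to S^1$ of nonzero weight, which gives Theorem A (Section 2). For $m\ge3$ we show that the order of the constant sphere divides $\gcd_{0<h<r}\binom rh$ (Section 3). This is an analogue of Özaydin's vanishing theorem [12]. It yields continuous sections of a vector bundle that violate the fiberwise Tverberg statement (Section 4).

To pass from continuous sections to finite point sets, we prove that linear combinations of Radon points approximate every continuous section (Section 5). In the counterexample, all but three of the sets $S_i$ serve only to make the transversal compute these Radon points (Section 6).

### Notation

We work with indexed families of points and allow repetitions. For such a family $X$, let $\operatorname{Tv}_r(X)$ be the set of points lying in the convex hulls of $r$ pairwise disjoint subfamilies. Unused members can be added to any part, so disjoint subfamilies are as good as partitions. The operation $\operatorname{Tv}_r$ commutes with affine isomorphisms.

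For $n=n(m,r)$ put
$$T_r=\{X\in(\mathbb R^m)^n: 0\in \operatorname{Tv}_r(X)\},\qquad U_r=(\mathbb R^m)^n\setminus T_r .$$
The set $T_r$ is closed and semialgebraic. We write $\Delta v=(v,\dots,v)$ for a constant family.

## 2. Codimension two

Identify $\mathbb R^2$ with $\mathbb C$. A *half-plane* means a set $\{x:\langle x,u\rangle\ge0\}$ with unit normal $u$. The *depth* of a family is the least number of its members in a half-plane.

Given $N$ nonzero vectors, list all real values of their arguments, with multiplicity, as a nondecreasing sequence $(\theta_j)_{j\in\mathbb Z}$ with $\theta_{j+N}=\theta_j+2\pi$. This sequence is unique up to a shift of the index, and locally it can be chosen to depend continuously on the vectors. The half-plane with normal $e^{\mathrm i\beta}$ contains fewer than $h$ of the vectors if and only if
$$\theta_j+\pi/2<\beta<\theta_{j+h}-\pi/2\quad\text{for some }j.\tag{2.1}$$

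The first lemma is essentially due to Birch [4].

**Lemma 2.1.** *A planar family of $N\ge3h$ vectors with depth at least $h$ has $h$ disjoint subfamilies, each containing $0$ in its convex hull.*

*Proof.* Use induction on $N$; the case $h=0$ is trivial. A zero vector can be used as one subfamily, and induction applies to the rest with $h-1$. So assume all vectors are nonzero.

Any finite union of half-planes is the union of at most three of them. If they cover the plane, this follows from Helly's theorem. Otherwise their normals lie in an open semicircle, and the two extreme half-planes suffice. Hence if $N>3h$, some vector lies in no half-plane containing exactly $h$ members. Delete it and apply induction.

If $N=3h$, then (2.1) gives $\theta_{j+h}-\theta_j\le\pi$ for all $j$. So each of the $h$ triples in positions $j,j+h,j+2h$ contains $0$ in its convex hull. ∎

**Proposition 2.2.** *Let $m=2$, $r\ge1$ and $n=3r-2$. There is a continuous map $\Phi:U_r\to S^1$ with $\Phi(\omega X)=\omega^n\Phi(X)$ for all $\omega\in S^1$.*

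*Proof.* For $r=1$ take $\Phi(x)=x/|x|$. Let $r\ge2$, so that $2r\le n$. We cover $U_r$ by two rotation-invariant open sets, define a map on each, and glue.

*The first set.* Let $O$ be the set of configurations of depth less than $r$. Clearly $O\subset U_r$. Call a unit vector $u$ *light* for $X$ if its half-plane contains fewer than $r$ members of $X$. Let $t_X(u)$ be the $r$-th largest of the numbers $\langle x_j,u\rangle$, and put $w_X(u)=\max(0,-t_X(u))$. This function is continuous in $(X,u)$, and it is positive exactly when $u$ is light. In particular, $O$ is open.

The origin is not in the convex hull of the light vectors. Otherwise, by Carathéodory's theorem, at most three of their half-planes would cover the plane, giving $n\le3(r-1)$. So for $X\in O$ the vector $\int_{S^1}w_X(u)\,u\,du$ is nonzero. Its normalization $\psi(X)\in S^1$ is continuous on $O$ and satisfies $\psi(\omega X)=\omega\psi(X)$.

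*The second set.* For a configuration of nonzero vectors put $d_j=\theta_{j+r}-\theta_j$. Let $O'$ consist of those $X\in U_r$ with no zero vector for which there are no $j,l$ such that
$$d_j\ge\pi,\qquad d_l\ge\pi,\qquad j,\ j+r,\ l,\ l+r\ \text{ are distinct modulo }n .$$
This set is open and rotation-invariant. On it define $P(X)=\prod_j x_j/|x_j|$.

*The two sets cover $U_r$.* Let $X\in U_r$ have depth at least $r$. If $X$ had a zero vector, the other $3(r-1)$ vectors would have depth at least $r-1$. Lemma 2.1 would then give $X\in T_r$. So $X$ has no zero vector.

Suppose $X$ had two disjoint pairs of oppositely directed vectors. The depth of a family of nonzero vectors is attained by a generic half-plane, and a generic half-plane contains exactly one vector of each pair. So the other $3(r-2)$ vectors would have depth at least $r-2$, and again $X\in T_r$. So there are no such pairs. Since all $d_j\le\pi$ by (2.1), it follows that $X\in O'$.

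*The overlap.* Let $X\in O\cap O'$. By (2.1), $d_j>\pi$ for some $j$. This $j$ is unique modulo $n$. Indeed, by the definition of $O'$, two different such residues would have the form $l$ and $l+r$. Then $\theta_{l+2r}-\theta_l>2\pi$, contrary to $2r\le n$.

The light vectors therefore form the single arc $(\theta_j+\pi/2,\ \theta_{j+r}-\pi/2)$, which has length at most $\pi$. Hence $\psi(X)=e^{\mathrm i\alpha}$ for a unique $\alpha$ in this interval. Put
$$\Lambda(X)=\sum_{h=1}^n(\theta_{j+h}-\alpha).$$
This number does not depend on the indexing or on the representative $j$. It is a continuous, rotation-invariant real function on $O\cap O'$, and $P=\psi^ne^{\mathrm i\Lambda}$ there.

Choose a rotation-invariant partition of unity $\chi+\chi'=1$ subordinate to $\{O,O'\}$. Define
$$\Phi=\psi^ne^{\mathrm i\chi'\Lambda}\ \text{ on }O,\qquad \Phi=Pe^{-\mathrm i\chi\Lambda}\ \text{ on }O',$$
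where the exponents are extended by zero off the overlap. The two formulas agree on the overlap, and $\Phi$ has the required properties. ∎

**Proof of Theorem A.** Regard $\mathbb R^{k+2}$ as the hyperplane $x_{k+3}=1$ in $\mathbb R^{k+3}$. Let $W$ be the set of vectors $z=v+\mathrm iw$ with $v,w\in\mathbb R^{k+3}$ orthonormal, and put $\pi_z(x)=\langle x,v\rangle+\mathrm i\langle x,w\rangle$. The quotient $W/S^1$ is the quadric $\{\sum z_j^2=0\}\subset\mathbb{CP}^{k+2}$, which has complex dimension $k+1$ and degree 2.

Let $n_j=3r_j-2$, and let $\Phi_j$ be the map of Proposition 2.2 for $r_j$. Define
$$\sigma_j(z)=\operatorname{dist}(\pi_zS_j,T_{r_j})\,\Phi_j(\pi_zS_j),$$
with value $0$ when $\pi_zS_j\in T_{r_j}$. This function is continuous and satisfies $\sigma_j(\omega z)=\omega^{n_j}\sigma_j(z)$. It is therefore a continuous section of $\mathcal O(n_j)$ over the quadric.

The Euler number of $\bigoplus_{j=0}^k\mathcal O(n_j)$ is $2n_0\cdots n_k\ne0$, so the sections have a common zero $z$. Then each $S_j$ has a partition into $r_j$ parts whose convex hulls all meet $\ker\pi_z$. The intersection of $\ker\pi_z$ with the hyperplane $x_{k+3}=1$ is thus nonempty, and it is the required $k$-flat. ∎

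## 3. The constant sphere is torsion when $m\ge3$

In this section $m\ge3$, $r\ge2$, $q=r-1$, $n=n(m,r)$, $T=T_r$ and $U=U_r$. Put
$$g(r)=\gcd_{0<h<r}\binom rh .$$
It is classical that $g(r)=p$ if $r$ is a power of a prime $p$, and $g(r)=1$ otherwise.

**Theorem 3.1.** *The kernel of $\Delta_*:\mathbb Z=\pi_{m-1}(\mathbb R^m\setminus0)\to\pi_{m-1}(U)$ contains $g(r)$.*

We will expand the class of the constant sphere as a sum over perfect matchings in many different ways, and then cancel the terms in pairs.

### 3.1. Reduction to homology

Fix a partition into $r$ nonempty parts. The choices of convex coefficients in all parts form a set of dimension $n-r=(r-1)m$. For each choice, the vanishing of the $r$ convex combinations imposes $rm$ independent linear equations on $X$. So $T$ has codimension at least $m$. By general position $U$ is $(m-2)$-connected, and the Hurewicz theorem gives $\pi_{m-1}(U)=H_{m-1}(U;\mathbb Z)$.

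For a continuous map $\phi:\mathbb R^m\to(\mathbb R^m)^n$ we use two kinds of classes in $H_{m-1}(U;\mathbb Z)$.

* If $\phi^{-1}(T)$ is bounded, $[\phi]$ is the image of a large positively oriented sphere. It is unchanged by homotopies during which the preimage of $T$ stays uniformly bounded.
* If $z$ is an isolated point of $\phi^{-1}(T)$, the *local class* of $\phi$ at $z$ is the image of a small positively oriented sphere about $z$. It is unchanged by homotopies during which a fixed punctured neighborhood of $z$ is mapped into $U$.

If $\phi^{-1}(T)$ is finite, then $[\phi]$ is the sum of the local classes. Put $\delta=[\Delta]$. We must show that $g(r)\delta=0$.

### 3.2. Special configurations

Write $\mathbb R^m=\mathbb R\times\mathbb R^{m-1}$. In $\mathbb R^{m-1}$, inequalities and minima are coordinatewise, $e_1,\dots,e_{m-1}$ is the standard basis, and $\mathbf 1=(1,\dots,1)$. Let $C=\{0\}\times\mathbb R^{m-1}_{\ge0}$.

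A *special configuration* consists of $2q+1$ *free* vectors $x,y_1,\dots,y_{2q}$, followed by $q$ copies of each of the vectors $(0,-e_t)$, $1\le t\le m-1$. The total number of vectors is $n$. Similar clustered configurations occur in the examples of Sierksma and White; see [3, 18].

**Lemma 3.2.** *A special configuration lies in $T$ if and only if there are $q+1$ disjoint subfamilies of the free vectors whose convex hulls contain points $(0,c_0),\dots,(0,c_q)$, respectively, with $\min(c_0,\dots,c_q)=0$.*

*Proof.* A convex combination equal to $0$ must give positive weight to some free vector. Normalizing the weights of the free vectors gives a point $(0,c)\in C$. Its coordinate $c_t$ is zero unless a copy of $(0,-e_t)$ was used. For each $t$, one of the $q+1$ parts contains no such copy. This proves necessity.

Conversely, give a copy of $(0,-e_t)$ to each subfamily whose point has positive $t$-th coordinate. There are at most $q$ such subfamilies. After this is done for every $t$, all the convex hulls contain $0$. ∎

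Call a vector *left* or *right* if its first coordinate is negative or positive, respectively. Suppose that $q$ of the $y_i$ are left and $q$ are right. Each subfamily in Lemma 3.2 that avoids $x$ then needs a left and a right vector. So the subfamilies must be $\{x\}$ and $q$ left–right pairs.

In particular, let $\{1,\dots,2q\}=L\sqcup R$ with $|L|=|R|=q$, and let
$$x=(s,a),\qquad y_i=(-1,a_i)\ \ (i\in L),\qquad y_j=(1,-b_j)\ \ (j\in R).$$
This configuration lies in $T$ if and only if
$$s=0\quad\text{and}\quad\min\bigl(\{a\}\cup\{a_i-b_{M(i)}:i\in L\}\bigr)=0\ \text{ for some bijection }M:L\to R.\tag{3.1}$$

Now fix
$$b_j=3j(e_1-e_2)\quad(1\le j\le2q),\qquad B=6q+1 .$$
All coordinates of $B\mathbf 1-b_j$ are positive, and
$$b_j+\mathbf 1\ge b_{j'}\quad\text{only if }j=j'.\tag{3.2}$$

For $I\subset L$ and an injection $M:I\to R$, let $\phi_M(s,a)$ be the configuration above with
$$a_i=b_{M(i)}+\mathbf 1\ \ (i\in I),\qquad a_i=B\mathbf 1\ \ (i\in L\setminus I).$$
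By (3.1) and (3.2), $\phi_M^{-1}(T)=\{0\}$.

A bijection $M:L\to R$ is an oriented perfect matching on $\{1,\dots,2q\}$, with arcs $i\to M(i)$. It determines $L$ and $R$. For such a matching put $\gamma(M)=[\phi_M]$.

### 3.3. Expansion over matchings

**Lemma 3.3.** *For every splitting $L\sqcup R$ with $|L|=|R|=q$, we have $\delta=\sum_M\gamma(M)$, where the sum runs over the bijections $M:L\to R$.*

*Proof.* **Step 1: $[\phi_\varnothing]=\delta$.** In $\phi_\varnothing$, move all $b_j$ linearly to $0$. By (3.1), the preimage of $T$ remains $\{0\}$. The vectors other than $x$ are now $q$ copies of each of
$$(1,0),\quad(-1,B\mathbf 1),\quad(0,-e_1),\ \dots,\ (0,-e_{m-1}).$$
These are the vertices of a simplex containing $0$ in its interior.

Next move each of these vectors linearly to $x$. If $x\ne0$, then $x$ lies in the cone spanned by some $m$ of the vertices. The linear functional equal to 1 on those vertices is positive on $x$. Throughout the motion it is therefore positive on all but at most $q$ vectors, so the configuration stays in $U$. The motion ends at $\Delta x$.

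**Step 2: adding one arc.** Let $M:I\to R$ be an injection, let $i\in L\setminus I$, and put $J=R\setminus M(I)$. We claim that
$$[\phi_M]=\sum_{j\in J}[\phi_{M\cup\{i\to j\}}].\tag{3.3}$$

Let $\Psi(s,a,a')$ be $\phi_M(s,a)$ with $a_i$ replaced by $a'$. By (3.1) and (3.2),
$$\Psi(s,a,a')\in T\iff s=0\ \text{ and }\ \min(a,a'-b_j)=0\ \text{ for some }j\in J.\tag{3.4}$$

For $a,w\in\mathbb R^{m-1}$, the *exchange path* $(\alpha,\alpha')$ runs linearly from $(a,w)$ to $(a,a)$, and then linearly to $(w,a)$. At all times, the number $\min(\alpha_t,\alpha'_t)$ equals $a_t$ if $a_t\le w_t$, and is at least $w_t$ otherwise.

Take $w=B\mathbf 1$. Then $\Psi(s,\alpha,\alpha')$ is a homotopy from $\phi_M$ to the map $\psi(s,a)=\Psi(s,B\mathbf 1,a)$. If $\Psi(s,\alpha,\alpha')\in T$, then (3.4) gives $s=0$ and $\|\min(\alpha,\alpha')\|_\infty\le6q<B$. Hence $\|a\|_\infty\le6q$. So $[\phi_M]=[\psi]$.

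By (3.4), $\psi^{-1}(T)=\{(0,b_j):j\in J\}$. The local class of $\psi$ at $(0,b_j)$ is the local class at $0$ of $\Psi(s,B\mathbf 1,b_j+a)$. Lowering $B\mathbf 1$ to $\mathbf 1$ in the second argument shows that it is also the local class at $0$ of
$$(s,a)\mapsto\Psi(s,\mathbf 1,b_j+a).\tag{3.5}$$

Now use the homotopy $\Psi(s,\alpha,b_j+\alpha')$, with the exchange path for $w=\mathbf 1$ run backwards. For $\|a\|_\infty<1$ we have $\alpha'\le\mathbf 1$, so by (3.2) only the index $j$ can satisfy (3.4). Also $\min(\alpha,\alpha')=a$. So in this neighborhood only $(s,a)=0$ is mapped into $T$. The homotopy ends at
$$\Psi(s,a,b_j+\mathbf 1)=\phi_{M\cup\{i\to j\}}(s,a).$$
Summing the local classes proves (3.3).

Start from Step 1 and apply (3.3) to the elements of $L$ in increasing order. This proves the lemma. ∎

### 3.4. Reversing an arc

**Lemma 3.4.** *If $M'$ is obtained from an oriented perfect matching $M$ by reversing one arc, then $\gamma(M')=-\gamma(M)$.*

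*Proof.* Let the arc be $i\to j$. Call the remaining arcs $i'\to j'$ the *other arcs*. Let $X(u,s,\xi)$ be the special configuration with
$$x=(s,\mathbf 1),\qquad y_j=u,\qquad y_i=-u+\xi,$$
and with $y_{i'}=(-1,b_{j'}+\mathbf 1)$ and $y_{j'}=(1,-b_{j'})$ on the other arcs.

Put $u_0=(1,-b_j)$ and $u_1=(-1,b_i)$. Apply (3.5) with the arc between $i$ and $j$ added last. It shows that $\gamma(M)$ and $\gamma(M')$ are the local classes at $(s,a)=0$ of
$$X\bigl(u_0,s,(0,a)\bigr)\qquad\text{and}\qquad X\bigl(u_1+(0,a),s,(0,a)\bigr),\tag{3.6}$$
respectively.

Call $u\ne0$ *good* if the line $\mathbb Ru$ meets neither $C\setminus\{0\}$ nor any of the cubes $\{-1\}\times(b_{j'}+[0,1]^{m-1})$ belonging to the other arcs. The good vectors form an open set containing $u_0$ and $u_1$.

This set is path-connected. The cubes are disjoint and $m-1\ge2$, so the good left vectors form a path-connected set, and so do the good right vectors. Every good vector with first coordinate $0$ has a ball of good vectors around it, which meets both sets. Finally, such a vector exists, namely $(0,e_1-e_2)$.

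**Claim.** *Let $u^*$ be good. For $(u,s,\xi)$ near $(u^*,0,0)$, if $X(u,s,\xi)\in T$, then $s=0$ and $\xi\in\mathbb Ru$.*

Consider $q+1$ disjoint subfamilies of the free vectors of $X(u^*,0,0)$ whose convex hulls all meet $C$. We first show that they are $\{x\}$ and the pairs of $M$.

Suppose that $u^*$ has nonzero first coordinate. Then the subfamilies are $\{x\}$ and $q$ left–right pairs. Up to positive scaling, $\{y_i,y_j\}=\{(-1,b),(1,-b)\}$ for some $b$. By (3.2), each $y_{i'}$ can be paired only with its own partner $y_{j'}$ or with $(1,-b)$. So any pairing different from that of $M$ pairs some $y_{i'}$ with $(1,-b)$, and pairs its partner $y_{j'}$ with $(-1,b)$. This requires $b_{j'}\le b\le b_{j'}+\mathbf 1$, which is excluded because $u^*$ is good.

Suppose instead that $u^*$ has first coordinate $0$. At most $q-1$ subfamilies contain a left vector. Since $\pm u^*\notin C$, every remaining subfamily contains $x$ or contains both $y_i$ and $y_j$. So one subfamily contains $x$, and a second contains $y_i$ and $y_j$. The other $q-1$ subfamilies each need a left and a right vector, and so they use up all remaining vectors. By (3.2) they are the pairs given by the other arcs.

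For a convex hull of finitely many points, missing the closed set $C$ is an open condition. So nearby configurations admit no other system of subfamilies either. In Lemma 3.2, the points $c$ supplied by $\{x\}$ and by the other arcs have all coordinates positive. Hence membership in $T$ forces $s=0$ and $0\in[y_i,y_j]$. This proves the claim.

Choose a path $u_\tau$ of good vectors from $u_0$ to $u_1$, and a reflection $D$ of $\mathbb R^{m-1}$. Put $A_0a=(0,a)$ and $A_1a=(0,Da)$. The matrices $(u_0\,|\,A_0)$ and $(u_1\,|\,A_1)$ both have determinant $1$. The first-column map $GL^+(m,\mathbb R)\to\mathbb R^m\setminus0$ is a fiber bundle with path-connected fibers. So there is a path $A_\tau$ from $A_0$ to $A_1$ such that every $(u_\tau\,|\,A_\tau)$ is invertible.

By the claim and compactness, the maps $(s,a)\mapsto X(u_\tau,s,A_\tau a)$ send a fixed punctured neighborhood of $0$ into $U$. Hence $\gamma(M)$ is the local class of $X(u_1,s,(0,Da))$. Since $D$ reverses orientation, $-\gamma(M)$ is the local class of $X(u_1,s,(0,a))$.

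Finally, by the claim, the homotopy $X(u_1+\tau(0,a),s,(0,a))$ preserves the local class. By (3.6) it ends at a map with local class $\gamma(M')$. ∎

### 3.5. Proof of Theorem 3.1

Let $1\le h\le q$ and fix a set $J\subset\{1,\dots,2q\}$ of size $q-h$. Sum Lemma 3.3 over the $\binom{q+h}{h}$ sets $L$ of size $q$ that contain $J$. This gives
$$\binom{q+h}{h}\delta=\sum_M\gamma(M),$$
where $M$ runs over the oriented perfect matchings in which every element of $J$ is a tail.

Since $|J|<q$, every such matching has an arc disjoint from $J$. Among these arcs, reverse the one containing the smallest label. This defines a fixed-point-free involution on the terms of the sum. By Lemma 3.4 the terms cancel in pairs.

So $\delta$ has finite order $N$, and $N$ divides $\binom{r-1+h}{h}$ for $1\le h\le r-1$. Equivalently, $(1-z)^{-r}=1$ in the ring $(\mathbb Z/N)[z]/(z^r)$. Then $(1-z)^r=1$ in that ring, so $N$ divides $\binom rh$ for $0<h<r$. Thus $N$ divides $g(r)$. ∎

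This final count is related to James's computation of the invariants of Specht modules [9, §24].

## 4. Continuous sections with disjoint Tverberg sets

Let $V=\mathbb R^{m+1}$, and let $\mathbb P=\mathbb{RP}^m$ be the space of lines through the origin in $V$. Let $Q\to\mathbb P$ be the rank $m$ vector bundle with fiber $V/\ell$ over $\ell$.

**Proposition 4.1.** *Let $m,r_0,r_1$ be as in Theorem B. There are families $F_0$ and $F_1$, consisting of $n(m,r_0)$ and $n(m,r_1)$ continuous sections of $Q$, such that*
$$\operatorname{Tv}_{r_0}(F_0(\ell))\cap \operatorname{Tv}_{r_1}(F_1(\ell))=\varnothing\qquad\text{for all }\ell\in\mathbb P.\tag{4.1}$$
*This property persists under uniformly small perturbations of the sections.*

*Proof.* Put $g=\gcd(g(r_0),g(r_1))$. By hypothesis, either $g=1$, or $g$ and $m$ are both odd.

Let $Z$ be the space of pairs $(X_0,X_1)$ of configurations in $\mathbb R^m$, of the stated sizes, with $\operatorname{Tv}_{r_0}(X_0)\cap\operatorname{Tv}_{r_1}(X_1)=\varnothing$. It is invariant under $GL(m,\mathbb R)$. It is open, because a common Tverberg point is witnessed by convex coefficients from a compact set.

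Define $\iota:\mathbb R^m\setminus0\to Z$ by $\iota(v)=(\Delta v,\Delta0)$. This map factors through $U_{r_0}\times\{\Delta0\}\subset Z$. By Theorem 3.1, the kernel of $\iota_*$ on $\pi_{m-1}$ contains $g(r_0)$. The homotopy $(\Delta((1-\tau)v),\Delta(-\tau v))$ stays in $Z$ and deforms $\iota$ to $v\mapsto(\Delta0,\Delta(-v))$. So the kernel also contains $g(r_1)$, and hence it contains $g$.

Give $\mathbb P$ its standard cell structure, with one $m$-cell attached to $\mathbb P'=\mathbb{RP}^{m-1}$. Trivialize the pullback of $Q$ to the closed $m$-disc. A nowhere zero section $\sigma$ of $Q|_{\mathbb P'}$ then gives a map $\bar\sigma:S^{m-1}\to\mathbb R^m\setminus0$. We claim that $\sigma$ can be chosen with $\deg\bar\sigma=\pm g$.

Take a vector $v$ outside the hyperplane defining $\mathbb P'$. The section $\ell\mapsto v+\ell$ has a single nondegenerate zero, which lies in the open $m$-cell. Its restriction to $\mathbb P'$ has degree $\pm1$. This settles the case $g=1$.

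Now let $m$ and $g$ be odd. The degree of $\bar\sigma$ is the obstruction cocycle of $\sigma$ in $C^m(\mathbb P;\mathbb Z_Q)=\mathbb Z$, where $\mathbb Z_Q$ is the orientation system of $Q$. By obstruction theory, every cohomologous cocycle is the obstruction cocycle of some nowhere zero section over $\mathbb P'$ [14, §§32–34]. The manifold $\mathbb P$ is orientable because $m$ is odd. The bundle $Q$ is not orientable, because its sum with the tautological line bundle is trivial. Poincaré duality gives
$$H^m(\mathbb P;\mathbb Z_Q)\cong H_0(\mathbb P;\mathbb Z_Q)=\mathbb Z/2 .$$
So every odd degree occurs, and the claim follows.

Over $\mathbb P'$ put $(F_0,F_1)=(\Delta\sigma,\Delta0)$. On the boundary of the disc this is the map $\iota\circ\bar\sigma$, which is null-homotopic in $Z$. Extending it over the disc gives sections satisfying (4.1). The last assertion holds because $Z$ is open and $\mathbb P$ is compact. ∎

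## 5. Radon points approximate all sections

Let $A=(a_0,\dots,a_{m+1})$ be an affinely independent family in $V$; we call it a *simplex*. Every $u\in V$ has a unique expression
$$u=\sum_i\lambda_i(u)a_i,\qquad\sum_i\lambda_i(u)=0,$$
and the $\lambda_i$ are linear. For $u\ne0$ put
$$\rho_A(u)=\frac{\sum_i|\lambda_i(u)|\,a_i}{\sum_i|\lambda_i(u)|}.$$
This vector depends only on the line $\ell=\mathbb Ru$. Its image in $V/\ell$ defines a continuous section $\bar\rho_A$ of $Q$. The point $\bar\rho_A(\ell)$ is the Radon point of the projection of $A$ along $\ell$.

The next lemma says that this point can be singled out using any number of parts.

**Lemma 5.1.** *Let $r\ge2$. Let $A^{(r)}$ consist of one copy of $a_0$ and $r-1$ copies of each of $a_1,\dots,a_{m+1}$, so that it has $n(m,r)$ members. If $\pi:V\to V/\ell$ is the projection, then $\operatorname{Tv}_r(\pi A^{(r)})\subset\{\bar\rho_A(\ell)\}$.*

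*Proof.* Let $\ell=\mathbb Ru$ and $y\in\operatorname{Tv}_r(\pi A^{(r)})$. The vectors $\alpha$ of convex coefficients with $\sum\alpha_i\pi(a_i)=y$ form a segment $[\alpha',\alpha'']$, possibly degenerate, parallel to $\lambda(u)$.

Each of the $r$ parts gives a point of this segment. For every $i$, some part contains no copy of $a_i$. So every coordinate vanishes somewhere on the segment, and hence at an endpoint. Thus $\alpha'$ and $\alpha''$ have disjoint supports, and their difference is a nonzero multiple of $\lambda(u)$. It follows that
$$\frac{\alpha_i'+\alpha_i''}{2}=\frac{|\lambda_i(u)|}{\sum_j|\lambda_j(u)|}\quad\text{for all }i,$$
so $y=\bar\rho_A(\ell)$. ∎

**Theorem 5.2.** *For $m\ge2$, the linear span of the sections $\bar\rho_A$ is uniformly dense in the space of continuous sections of $Q$.*

The use of duality and ridge functions in the proof follows Cybenko's approximation theorem [7].

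*Proof.* Identify sections of $Q$ with continuous maps $f:S^m\to V$ satisfying $f(-u)=f(u)$ and $f(u)\perp u$. Suppose the span is not dense. By the Hahn–Banach and Riesz theorems, it is annihilated by a nonzero even vector measure tangent to the sphere.

The span is invariant under $SO(m+1)$, which acts transitively on $S^m$. Convolve the measure with a suitable member of a smooth approximate identity on this group. We obtain a nonzero smooth even map $\mu:S^m\to V$ with
$$\langle\mu(u),u\rangle=0,\qquad\int_{S^m}\langle\mu(u),\rho_A(u)\rangle\,du=0\quad\text{for every simplex }A.\tag{5.1}$$
We show that these conditions force $\mu=0$.

**Step 1: degenerating the simplex.** Let $s,t$ be linearly independent linear functionals on $V$, and let $a\neq0$ lie in $\ker s\cap\ker t$. Extend $a$ to a basis $a,w_4,\dots,w_{m+1}$ of $\ker s\cap\ker t$. Choose $v_1,v_2$ with $s(v_1)=t(v_2)=1$ and $s(v_2)=t(v_1)=0$. For $\varepsilon>0$ consider the simplex
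$$A_\varepsilon=(0,\ a+\varepsilon v_1,\ a+\varepsilon v_2,\ -a,\ w_4,\dots,w_{m+1}).$$
Write $s,t$ for $s(u),t(u)$. As $\varepsilon\to0$,
$$\varepsilon\lambda(u)\to\bigl(-2(s+t),\ s,\ t,\ s+t,\ 0,\dots,0\bigr).$$
So outside the null set $\{s=t=0\}$ we have $\rho_{A_\varepsilon}(u)\to K(s,t)\,a$, where
$$K(s,t)=\frac{|s|+|t|-|s+t|}{|s|+|t|+3|s+t|}.$$
The maps $\rho_{A_\varepsilon}$ are uniformly bounded for $\varepsilon\le1$. By (5.1) and dominated convergence,
$$\int_{S^m}K(s(u),t(u))\,\langle\mu(u),a\rangle\,du=0.\tag{5.2}$$

**Step 2: restricting to affine hyperplanes.** Extend $\mu$ to $V\setminus0$ so that it is positively homogeneous of degree $-(m+1)$. Let $H$ be an affine hyperplane not containing $0$. Central projection from $H$ to an open hemisphere has Jacobian proportional to $|x|^{-(m+1)}$. The function $K$ is homogeneous of degree $0$, and the integrand in (5.2) is even. So (5.2) also holds with the integral taken over $H$.

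Identify $H$ isometrically with $\mathbb R^m$, and let $\nu:\mathbb R^m\to\mathbb R^m$ be the component of $\mu|_H$ tangent to $H$. It is smooth and integrable.

Let $\xi,a\in\mathbb R^m$ be nonzero and orthogonal, and let $b\in\mathbb R$ and $\eta>0$. The two affine functions $\langle\xi,x\rangle-b\pm\eta$ on $H$ extend to linearly independent linear functionals on $V$. Both functionals vanish on the tangent vector $a$. Hence
$$\int_{\mathbb R^m}\beta\!\left(\frac{\langle\xi,x\rangle-b}{\eta}\right)\langle\nu(x),a\rangle\,dx=0,\qquad\text{where }\beta(\theta)=K(\theta+1,\theta-1).$$

The function $\beta$ is continuous, positive on $(-1,1)$ and zero elsewhere. Its normalized dilates form an approximate identity. Therefore the push-forward of the finite measure $\langle\nu(x),a\rangle\,dx$ under $x\mapsto\langle\xi,x\rangle$ is zero.

In particular, the Fourier transform satisfies $\langle\hat\nu(\xi),a\rangle=0$ whenever $\xi\ne0$ and $a\perp\xi$. So $\xi_i\hat\nu_j=\xi_j\hat\nu_i$, which means $\partial_i\nu_j=\partial_j\nu_i$. In other words, the 1-form $\omega=\sum\mu_i\,dx_i$ on $V\setminus0$ restricts to a closed form on $H$.

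**Step 3: using homogeneity.** If $x,v,w\in V$ are linearly independent, there is an affine hyperplane that passes through $x$, is parallel to $v$ and $w$, and misses $0$. By Step 2, $d\omega_x(v,w)=0$. Since $\dim V\ge3$, such triples are dense. So $d\omega=0$ on $V\setminus0$.

Differentiate the identity $\sum_ix_i\mu_i=0$, and use $d\omega=0$ and Euler's formula:
$$0=\mu_j+\sum_ix_i\,\partial_j\mu_i=\mu_j+\sum_ix_i\,\partial_i\mu_j=\mu_j-(m+1)\mu_j=-m\mu_j .$$
Hence $\mu=0$, a contradiction. ∎

## 6. Proof of Theorem B

By Proposition 4.1 and Theorem 5.2, we may assume that the families $F_0,F_1$ in (4.1) consist of finite linear combinations of sections $\bar\rho_A$. So for some $k_0\ge3$ and every $k\ge k_0$, there are simplices $A_3,\dots,A_k$ in $V$ and real numbers $c_{ij\nu}$ such that
$$F_i=\Bigl(\sum_{\nu=3}^kc_{ij\nu}\,\bar\rho_{A_\nu}\Bigr)_{1\le j\le n(m,r_i)},\qquad i=0,1.$$
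To increase $k$, add arbitrary simplices with zero coefficients.

Let $r_2,\dots,r_k\ge2$ be arbitrary. Adjoin $k-1$ new basis vectors to $V$:
$$E=V\oplus\mathbb Re_*\oplus\mathbb Re_3\oplus\dots\oplus\mathbb Re_k,\qquad\dim E=k+m .$$
Define $k+1$ families in $E$ by
$$\begin{aligned}
S_i&=\Bigl(\sum_{\nu=3}^kc_{ij\nu}\,e_\nu-e_*\Bigr)_{1\le j\le n(m,r_i)}&&(i=0,1),\\
S_2&=n(m,r_2)\text{ copies of the origin},\\
S_\nu&=A_\nu^{(r_\nu)}-e_\nu&&(3\le\nu\le k).
\end{aligned}$$
Each $S_i$ has $n(m,r_i)$ members.

Suppose that there are partitions and a $k$-flat $\Pi$ as in the conjecture. Because of $S_2$, the flat $\Pi$ contains the origin. Let $\pi:E\to E/\Pi$ be the quotient map; its target has dimension $m$. Then $0\in\operatorname{Tv}_{r_i}(\pi S_i)$ for every $i$. After translation, these conditions read
$$\pi(e_\nu)\in\operatorname{Tv}_{r_\nu}\bigl(\pi A_\nu^{(r_\nu)}\bigr)\qquad(3\le\nu\le k),\tag{6.1}$$
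$$\pi(e_*)\in\operatorname{Tv}_{r_i}\Bigl(\bigl(\textstyle\sum_\nu c_{ij\nu}\,\pi(e_\nu)\bigr)_j\Bigr)\qquad(i=0,1).\tag{6.2}$$

By (6.1), every $\pi(e_\nu)$ lies in $\pi(V)$. By (6.2), so does $\pi(e_*)$. Hence $\pi|_V$ is surjective. Its kernel is a line $\ell$, and we may identify $E/\Pi$ with $V/\ell$.

Lemma 5.1 and (6.1) now give $\pi(e_\nu)=\bar\rho_{A_\nu}(\ell)$ for all $\nu$. Substituting into (6.2), we obtain
$$\pi(e_*)\in\operatorname{Tv}_{r_0}(F_0(\ell))\cap\operatorname{Tv}_{r_1}(F_1(\ell)).$$
This contradicts (4.1). So the families $S_0,\dots,S_k$ admit no such partitions and flat.

It remains to remove repeated points. The tuples $(S_0,\dots,S_k)$ that satisfy the conclusion of the conjecture form a closed set. Indeed, along a convergent sequence of such tuples we may pass to a subsequence with fixed partitions. The flats all meet a bounded set, so a further subsequence of them converges, and the limit flat works for the limit tuple.

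Hence every sufficiently small perturbation of our families is again a counterexample. We choose one whose points are distinct, rational and in general position. ∎

The center transversal theorem [8, 20], which the conjecture was designed to refine, holds without any arithmetic hypothesis. Theorem C shows that its refinement by Tverberg partitions holds without such a hypothesis exactly in codimensions one and two.
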